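\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\Cl}{\mathcal C}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathrm d}

\title{Frozen percolation on $\Z^d$ with long edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
In frozen percolation, edges open at independent random times, but a cluster stops growing as soon as it is infinite. Aldous constructed this process on the 3-regular tree, while Benjamini and Schramm observed that it does not exist on the square lattice. We construct it on $\Z^d$, in every dimension $d\geq1$, when each edge $\{x,y\}$ is activated with a rate that is at least a constant times $|x-y|^{-d-\alpha}$ for some $\alpha<d$. Every ergodic solution shows self-organised criticality: the freezing times have a continuous law, infinitely many clusters of density zero are frozen, the unfrozen part is exactly critical at typical freezing times, and the sizes of its clusters obey power-law bounds. On $\Z$, the behaviour changes at $\alpha=1$. There the process still exists, but it is a.s.\ determined by the activation times and clusters freeze only at a deterministic discrete set of times. A key step, which is also valid for nearest-neighbour edges, is that in any translation invariant solution the unfrozen part is ordinary percolation on a random set.
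\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

Frozen percolation is a model of gelation due to Aldous \cite{Ald00}. Each edge of an infinite graph has an independent activation time, at which it opens unless one of its endvertices already lies in an infinite open cluster. Since this rule refers to infinitely many edges at once, it is an equation, and it need not have a solution. Aldous found a solution on the 3-regular tree and showed that it exhibits self-organised criticality: after the critical time, finite clusters keep looking like critical percolation clusters, although no parameter has been tuned. On the square lattice there is no solution, by an observation of Benjamini and Schramm (see \cite[Section~3]{BT01}).

Most of what is known since then concerns trees, the complete graph, or the plane. R\'ath, Swart and Terpai \cite{RST21} proved that Aldous' solution is not a function of the activation times. R\'ath, Swart and Sz\H{o}ke \cite{RSS21} allowed freezing only at a prescribed set of times, and showed that the answer to this question of endogeny depends on the set. Self-organised criticality on the complete graph was established in \cite{Rat09,MN14}. In the plane, natural approximations of the process behave very differently \cite{BLN12,BKN18}. For $\Z^d$ with $d\geq3$, existence is open \cite[Section~1]{RSY26}, and the known results are about a single round of freezing: if the infinite cluster is removed just after the critical time, then a new one soon appears in high dimensions \cite{ADKS15} and on many nonamenable graphs \cite{AST14}, but not in the plane \cite{KMS15}.

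In the present paper we solve the existence problem on $\Z^d$ in the setting of long-range percolation, in the whole range $\alpha<d$ in which the ordinary model is known from \cite{Ber02,Hut21} to have a continuous transition in every dimension, and we show that the solutions are critical. We know of no earlier translation invariant construction on an amenable graph in which freezing actually takes place. The nearest-neighbour problem for $d\geq3$ remains open. Of our results, only Theorem~\ref{T:law} applies to it.

\subsection{Frozen percolation on $\Z^d$}

We write $|x|$ for the supremum norm of $x\in\Z^d$. Throughout, $J:\Z^d\to[0,\infty)$ satisfies
\begin{equation}\label{J}
J(0)=0,\qquad J(x)=J(-x),\qquad\sum_xJ(x)=1,\qquad\sum_xJ(x)\log(1+|x|)<\infty.
\end{equation}
The third condition only fixes the unit of time. Let $E$ be the set of \emph{edges} $e=\{x,y\}$ with $J_e:=J(x-y)>0$. The \emph{activation times} $\tau=(\tau_e)_{e\in E}$ are independent, and $\tau_e$ is exponentially distributed with rate $J_e$. We set $E^t:=\{e:\tau_e\leq t\}$. Almost surely, the $\tau_e$ are distinct and each $E^t$ is locally finite. We say that $x$ \emph{percolates} in a set of edges if its cluster is infinite, and we let $t_c$ denote the critical time for percolation in $E^t$. By counting paths, $t_c\geq1$.

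Following \cite{RSS21}, we fix a \emph{set of possible freezing times} $\Xi$, which is a relatively closed subset of $(0,\infty)$. A random set $\F\subset E$ \emph{solves the frozen percolation equation} if a.s., for all edges $e=\{x,y\}$,
\begin{equation}\label{froz}
e\in\F\quad\Longleftrightarrow\quad
x\mbox{ or }y\mbox{ percolates in }E^t\setminus\F\mbox{ for some }t\in\Xi\cap(0,\tau_e].
\end{equation}
Edges in $\F$ are \emph{frozen} and edges in $E^t\setminus\F$ are \emph{open} at time $t$. The main case is $\Xi=(0,\infty)$, which is Aldous' rule. A solution is called \emph{stationary} or \emph{ergodic} if the joint law of $(\tau,\F)$ has this property with respect to translations. Since $\tau$ is ergodic, the ergodic components of a stationary solution are again solutions.

Our main assumption is that for some $c_0>0$ and $0<\alpha<d$,
\begin{equation}\label{LR}
J(x)\geq c_0|x|^{-d-\alpha}\qquad(x\neq0).
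\end{equation}

\begin{theorem}[Existence]\label{T:exist}
Assume \eqref{LR}. Then for each set of possible freezing times, and in particular for $\Xi=(0,\infty)$, the frozen percolation equation \eqref{froz} has a stationary ergodic solution.
\end{theorem}

We prove Theorem~\ref{T:exist} in Subsection~\ref{S:exist}. Since $c_0$ may be arbitrarily small, it shows that arbitrarily weak long edges remove the obstruction of Benjamini and Schramm on $\Z^2$. For $d\geq3$, it covers kernels $J$ with finite variance.

\subsection{Burning times}

Let $\Cl_t(x)$ be the cluster of $x$ in $E^t\setminus\F$. We define the \emph{burning time} of $x$ and the set of vertices that are \emph{unburnt} at time $t$ by
\begin{equation}\label{Y}
Y_x:=\inf\big\{t\in\Xi:|\Cl_t(x)|=\infty\big\},\qquad V_t:=\{x\in\Z^d:Y_x>t\},
\end{equation}
with $\inf\emptyset:=\infty$. On trees, one singles out a solution by imposing independence conditions in addition to stationarity \cite{RST21,RSS21}. On $\Z^d$, a strong form of independence is automatic. The following theorem needs only \eqref{J}.

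\begin{theorem}[Law of the unburnt part]\label{T:law}
Let $\F$ be a stationary solution of \eqref{froz}, for any $\Xi$, and let $t>0$. Then conditional on $V_t$, the activation times $(\tau_e)_{e\subset V_t}$ are independent and exponentially distributed with rates $J_e$.
\end{theorem}

The proof is in Section~\ref{S:law}. It rests on a property of finite systems with lightning whose analogue on the complete graph is well known (see, e.g., \cite{RSY26}).

By \emph{percolation on $V\subset\Z^d$ with parameter $s$} we mean the random graph on $V$ in which the edges $e\subset V$ are open independently with probabilities $1-e^{-sJ_e}$. If $V$ is random, this is understood conditionally on $V$. We write $E^s[V]$ for the graph with vertex set $V$ and edge set $\{e\in E^s:e\subset V\}$. Theorem~\ref{T:law} implies that for all $s,t>0$, the graph $E^s[V_t]$ is percolation on $V_t$ with parameter $s$.

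\subsection{Self-organised criticality}

Under \eqref{LR}, we set
\begin{equation}\label{exps}
\gamma:=\frac{d-\alpha}{2d+\alpha},\qquad\kappa:=\frac d{2d+\alpha},
\end{equation}
and we let $C$ denote finite constants that depend only on $d,\alpha,c_0$. We measure the size of unburnt clusters by
\[
g_n(t):=\E\big[|\Cl_t(0)|\wedge n\,;\,Y_0>t\big].
\]

\begin{theorem}[Self-organised criticality]\label{T:soc}
Assume \eqref{LR}, let $\Xi=(0,\infty)$, and let $\F$ be any stationary ergodic solution of \eqref{froz}. Then:
\begin{enumerate}
\item For all $t>0$ and $n\geq1$, one has $g_n(t)\leq Ct^{-\kappa}n^{1-\gamma}$, and hence
\[
\P\big[n\leq|\Cl_t(0)|<\infty\big]\leq Ct^{-\kappa}n^{-\gamma}.
\]
In particular, a.s.\ every vertex burns.
\item For all $0<a<b<\infty$,
\[
\liminf_{n\to\infty}\frac1{\sqrt n}\int_a^b\frac{g_n(t)}{\sqrt t}\,\di t\geq\P[a<Y_0\leq b].
\]
\item For all $0<a<b<\infty$, one has $\P[a<Y_0\leq b]\leq C(b-a)^{2\gamma}$. Almost surely, $E\setminus\F$ has infinitely many infinite clusters, and each has density zero.
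\item The support $\Sigma$ of the law of $Y_0$ is an unbounded perfect set with minimum $t_c$. If $t$ is a limit of points of $\Sigma\cap(t,\infty)$, which holds for all but countably many $t\in\Sigma$, then the critical parameter for percolation on $V_t$ is a.s.\ equal to $t$.
\end{enumerate}
\end{theorem}

We prove Theorem~\ref{T:soc} in Subsection~\ref{S:soc}. Parts (i) and (ii) say that on each time interval in which freezing takes place, the time average of $g_n$ lies between constant multiples of $n^{1/2}$ and $n^{1-\gamma}$. The two exponents meet as $\alpha\to0$. For example, if $J(x)$ is proportional to $|x|^{-d}(\log(1+|x|))^{-3}$, then \eqref{LR} holds for every $\alpha>0$ and the time average is $n^{1/2+o(1)}$, as on the tree.

\subsection{Almost sure uniqueness}

The condition $\alpha<d$ cannot be dropped from Theorem~\ref{T:soc}. At $\alpha=d=1$, Aldous' rule selects a discrete set of freezing times of its own accord, and the process resembles the endogenous models of \cite{RSS21}.

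\begin{theorem}[Inverse square rates]\label{T:unique}
Let $d=1$ and $\Xi=(0,\infty)$, and assume that $J(x)\leq\beta x^{-2}$ $(x\neq0)$ for some $\beta<\infty$. Then \eqref{froz} has a solution that is a function of $\tau$, and every solution is a.s.\ equal to it. There is a deterministic, locally finite set $\{t_1<t_2<\cdots\}\subset[1,\infty)$, possibly finite or empty, that a.s.\ contains all finite burning times. Moreover, $\P[Y_0=t_k]\geq c(\beta t_k)^{-1/2}$, where $c>0$ is universal.
\end{theorem}

The proof is in Subsection~\ref{S:unique}. If $J(x)$ is proportional to $x^{-2}$, then $t_1=t_c$, which is finite by \cite{NS86}. By Theorems \ref{T:exist} and \ref{T:unique}, frozen percolation on $\Z$ with rates proportional to $|x|^{-1-\alpha}$ exists for every $\alpha>0$. We leave the following questions open.

\begin{quote}
\textbf{Question 1} Under \eqref{LR}, is the ergodic solution unique in law, and is $\Sigma$ the whole half-line $[t_c,\infty)$?

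\textbf{Question 2} Under \eqref{LR}, is it true that no stationary solution is a function of $\tau$? On $\Z$, this would place a transition between endogeny and nonendogeny at $\alpha=1$.
\end{quote}

\subsection{Percolation on a stationary set}

We obtain solutions as limits of models with finite $\Xi$. The danger is that the limit contains infinite clusters that fail to burn, because in the approximating models they are cut into large pieces by burnt vertices. To rule this out, we need an estimate for percolation on $V_t$. We have no correlation inequalities or mixing properties for this set, so we prove an estimate that holds for all stationary sets. For percolation on $V$, we write $\Cl(x)$ for the cluster of $x$, with $\Cl(x):=\emptyset$ if $x\notin V$.

\begin{proposition}[Uniform power-law bound]\label{P:power}
Assume \eqref{LR}. Consider percolation with parameter $t>0$ on a stationary random set $V\subset\Z^d$, and assume that a.s.\ all clusters are finite. Then
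\[
\E\big[|\Cl(0)|\wedge n\big]\leq Ct^{-\kappa}n^{1-\gamma}\qquad(n\geq1).
\]
\end{proposition}

\begin{proposition}[Gap in the percolation probability]\label{P:gap}
Let $d=1$ and $J(x)\leq\beta x^{-2}$. Consider percolation with parameter $t>0$ on a stationary random set $V\subset\Z$, and assume that the resulting random graph is ergodic. Then $\theta:=\P[|\Cl(0)|=\infty]$ satisfies either $\theta=0$ or $\theta\geq c(\beta t)^{-1/2}$, where $c>0$ is universal.
\end{proposition}

For $V=\Z^d$, the decay exponent $\gamma$ in Proposition~\ref{P:power} is due to Hutchcroft \cite{Hut21}, who made Berger's continuity theorem \cite{Ber02} quantitative. We borrow his idea of playing long edges off against a bound on the probability that an edge joins two large clusters, a type of bound that goes back to \cite{AKN87}. His proof uses Harris' inequality and sharpness of the phase transition, which are not available after averaging over $V$. We replace them by a convexity argument for one dyadic range of cluster sizes at a time, and by an iteration on the exponent. Lemma~\ref{L:speed} below is a version of an inequality of O'Donnell and Servedio \cite{OS07}; see \cite{DM23} for uses in percolation.

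For $V=\Z$, Proposition~\ref{P:gap} is due to Aizenman and Newman \cite{AN86}. Our proof adapts the renormalisation of Duminil-Copin, Garban and Tassion \cite{DGT24}, and handles the dependence in $V$ by the maximal ergodic theorem.

\section{The unburnt part}\label{S:law}

\subsection{Frozen edges and burning times}

\begin{lemma}[Frozen edges]\label{L:FY}
Let $\F\subset E$ be a random set and define $Y$ by \eqref{Y}. Then $Y_x\geq t_c$, and the infimum in \eqref{Y} is attained if it is finite. The set $\F$ solves \eqref{froz} if and only if
\begin{equation}\label{FY}
\F=\big\{e=\{x,y\}:\tau_e\geq Y_x\wedge Y_y\big\}.
\end{equation}
In this case, $Y_x=Y_y$ for each edge $\{x,y\}\notin\F$.
\end{lemma}

\begin{proof}
If $\Cl_s(x)$ is finite, then by local finiteness of $E^{s+1}$, it equals $\Cl_t(x)$ for $t$ slightly larger than $s$. So $\{t:|\Cl_t(x)|=\infty\}$ is a closed subset of $[t_c,\infty)$, and the infimum is attained. The right-hand side of \eqref{froz} therefore says that $Y_x\wedge Y_y\leq\tau_e$. If $\{x,y\}\notin\F$ and $Y_x\wedge Y_y<\infty$, then at this time $x$ and $y$ lie in the same infinite cluster, so $Y_x=Y_y$.
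\end{proof}

It follows that for any solution,
\begin{equation}\label{clus}
\Cl_t(x)\mbox{ is the cluster of $x$ in }E^t[V_t]\qquad(x\in V_t),
\end{equation}
and that this cluster is finite if $t\in\Xi$.

If $\Xi=\{t_1<t_2<\cdots\}$ is finite or increases to infinity, then a solution can be written down directly. Put
\begin{equation}\label{rec}
V^0:=\Z^d,\qquad V^k:=\big\{x\in V^{k-1}:x\mbox{ does not percolate in }E^{t_k}[V^{k-1}]\big\}.
\end{equation}
Let $Y_x:=t_k$ on $V^{k-1}\setminus V^k$ and $Y_x:=\infty$ on $\bigcap_kV^k$, and define $\F$ by \eqref{FY}. Then $Y_x=Y_y$ for $\{x,y\}\notin\F$. Since a.s.\ no activation time lies in $\Xi$, for $x\in V^{k-1}$ the set $\Cl_{t_k}(x)$ is the cluster of $x$ in $E^{t_k}[V^{k-1}]$. Thus \eqref{Y} holds and $\F$ is a solution. It is a translation covariant function of $\tau$, and hence stationary and ergodic.

\subsection{A finite model with lightning}

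Fix $t>0$, a finite set $\La\subset\Z^d$, and \emph{lightning times} $\sigma:\La\to[0,t]\cup\{\infty\}$. Consider the following process on $\La$, run up to time $t$. At time $\sigma(x)$, the current open cluster of $x$ burns. At time $\tau_e$, an edge $e\subset\La$ opens, provided neither endvertex has burnt. Lightning acts first in case of a tie. Let $W(\sigma)$ be the set of vertices that have not burnt by time $t$.

\begin{lemma}[Deterministic lightning]\label{L:light}
For deterministic $\sigma$ and $W\subset\La$, the event $\{W(\sigma)=W\}$ is independent of $(\tau_e)_{e\subset W}$.
\end{lemma}

\begin{proof}
Let $Y'_z$ be the burning times when the same process is run on $\La\setminus W$ alone. We claim that $W(\sigma)=W$ if and only if
\[
\sigma(x)=\infty,\qquad Y'_z\leq t,\qquad\tau_{\{x,z\}}\geq Y'_z\qquad(x\in W,\ z\in\La\setminus W),
\]
where $\tau_{\{x,z\}}:=\infty$ if $\{x,z\}\notin E$. These conditions do not involve edges inside $W$, so the claim implies the lemma.

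If the conditions hold, then by induction over the event times, no edge between $W$ and $\La\setminus W$ opens. So the two parts evolve separately and $W(\sigma)=W$. Conversely, assume $W(\sigma)=W$. The endvertices of an edge that has opened burn together, so no edge between $W$ and $\La\setminus W$ opens by time $t$. The burning times in $\La\setminus W$ are therefore the $Y'_z$, and the conditions follow.
\end{proof}

\subsection{Proof of Theorem~\ref{T:law}}

Let $\La:=\{0,\ldots,R-1\}^d$. We will show that with high probability, $V_t\cap\La$ is one of the sets $W(\sigma)$, with $\sigma$ in a deterministic list that is short enough for a union bound.

\emph{Step 1: lightning at the boundary.} Let $\partial$ be the set of $x\in\La$ that are incident to an edge of $E^t$ that leaves $\La$. Put $\sigma_0(x):=Y_x$ if $x\in\partial$ and $Y_x\leq t$, and $\sigma_0(x):=\infty$ otherwise. We claim that
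\begin{equation}\label{Wsig}
V_t\cap\La=W(\sigma_0).
\end{equation}
We check by induction over the finitely many relevant times $s\leq t$ that the finite model and the solution have the same burnt vertices and open edges in $\La$. Suppose that they agree before time $s$. If $x$ burns at time $s$ in the finite model, then $x$ is joined by open edges to some $z$ with $Y_z=s$, so $Y_x=s$. Conversely, if $Y_x=s$, then $\Cl_s(x)$ is infinite, all its vertices have burning time $s$, and by \eqref{FY} its open edges were activated before $s$. Following an open path from $x$ until it first leaves $\La$, we find $z\in\partial$ with $\sigma_0(z)=s$. So $x$ burns at time $s$ in the finite model. By \eqref{FY}, an edge that is activated at time $s$ is then treated in the same way in both processes. This proves \eqref{Wsig}.

\emph{Step 2: a short list.} We have
\[
\E|\partial|\leq tR^d\sum_yJ(y)\Big(1\wedge\frac{d|y|}R\Big)=o\Big(\frac{R^d}{\log R}\Big),
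\]
by \eqref{J} and dominated convergence, since $(1\wedge d|y|/R)\log R$ is at most a constant times $\log(1+|y|)$. Choose integers $K_R=o(R^d/\log R)$ such that $\P[|\partial|>K_R]\to0$.

Divide $[0,t]$ into $M:=R^{3d}$ equal cells. Let $\mathcal S_R$ be the set of all $\sigma$ that are finite in at most $K_R$ vertices, and whose finite values are endpoints of cells. Then
\begin{equation}\label{list}
|\mathcal S_R|\leq\big(R^d(M+1)+1\big)^{K_R}=e^{o(R^d)}.
\end{equation}
The probability that some cell contains the activation times of two edges in $\La$ is at most $M(R^dt/M)^2\to0$, and a.s.\ no activation time is an endpoint of a cell. Now $W(\sigma)$ depends on $\sigma$ only through which values $\sigma(x)$ are finite, and which of the inequalities $\sigma(x)\leq\tau_e$ hold for $e\subset\La$ with $\tau_e\leq t$. If each cell contains at most one such $\tau_e$, we can move each finite $\sigma_0(x)$ to one of the endpoints of its cell without changing these inequalities. Hence
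\begin{equation}\label{inlist}
\P\big[V_t\cap\La=W(\sigma)\mbox{ for some }\sigma\in\mathcal S_R\big]\to1\qquad(R\to\infty).
\end{equation}

\emph{Step 3: the union bound.} Fix $A=\{0,\ldots,\ell-1\}^d$, a set $B\subset A$, and a measurable function $f$ of $(\tau_e)_{e\subset B}$ with $|f|\leq1$ and $\E f=0$. Let $f_x$ be its translate by $x$, and for $W\subset\La$ put
\[
S(W):=\sum_{x:\,x+A\subset\La}1_{\{W\cap(x+A)=x+B\}}f_x.
\]
This is a function of $(\tau_e)_{e\subset W}$. If we split the sum into $q:=\ell^d$ parts according to $x$ modulo $\ell$, then each part is a sum of at most $R^d$ independent centred terms bounded by one. By Lemma~\ref{L:light} and Hoeffding's inequality, for deterministic $\sigma$ and $\eps>0$,
\[
\P\big[|S(W(\sigma))|>\eps R^d\big]\leq2q\exp\big(-\eps^2R^d/(2q^2)\big).
\]
With \eqref{list} and \eqref{inlist}, this shows that the bounded random variables $R^{-d}S(V_t\cap\La)$ tend to zero in probability. By stationarity, their means tend to $\E[1_{\{V_t\cap A=B\}}f]$, which is therefore zero. So given $V_t\cap A=B$, the variables $(\tau_e)_{e\subset B}$ have their original joint law. By stationarity this holds for every cube $A$, and letting $A\uparrow\Z^d$ proves the theorem.\qed

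\section{Percolation on a stationary set}

In this section we consider percolation with parameter $t$ on a stationary set $V$, and prove Propositions \ref{P:power} and \ref{P:gap}. We write $p_e:=1-e^{-tJ_e}$, we let $\omega_e$ be the indicator that $e$ is open, and we let $\P^V$ and $\E^V$ denote probability and expectation given $V$.

\subsection{Pivotal edges}

Let $j$ be a symmetric kernel with $0\leq j\leq J$ and put $\|j\|:=\sum_yj(y)$. For $k\geq1$, define
\begin{equation}\label{Dk}
D_k(j):=\E\Big[\sum_{x\in\Cl(0)}\ \sum_{y\in V\setminus\Cl(0)}j(y-x)\,1_{\{|\Cl(0)|<k\leq|\Cl(0)|+|\Cl(y)|\}}\Big].
\end{equation}
This is the expected $j$-weight of the closed edges that are pivotal for the event $\{|\Cl(0)|\geq k\}$. We bound it from above and from below.

\begin{lemma}[Upper bound]\label{L:speed}
One has $\displaystyle D_k(j)\leq\sqrt{\frac{\|j\|}{tk}}\;\E\big[|\Cl(0)|\wedge k\big]$.
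\end{lemma}

\begin{proof}
Condition on $V$ with $0\in V$, and let $f:=1_{\{|\Cl(0)|\geq k\}}$. Explore the cluster of $0$ as follows. In each step, select by a fixed rule a vertex that has been discovered but not yet selected, and reveal all edges in $V$ at this vertex that are not yet revealed. Stop when at least $k$ vertices have been discovered or the cluster is exhausted. This takes at most $|\Cl(0)|\wedge k$ steps.

Let $R_e$ be the event that $e$ is revealed. It does not depend on $\omega_e$, and outside $R_e$, neither does $f$. Hence
\[
\E^V\big[f(\omega_e-p_e)1_{R_e}\big]=\E^V\big[f(\omega_e-p_e)\big]=p_e\,\P^V[e\mbox{ is closed and pivotal}].
\]
It follows that
\[
D_k(j)=\E[fZ]\quad\mbox{with}\quad Z:=\sum_e\frac{j_e}{p_e}(\omega_e-p_e)1_{R_e},
\]
where $Z:=0$ if $0\notin V$. The sum of the expected absolute values of the terms is at most $2k\|j\|$, which justifies the interchange of sum and expectation.

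Grouping the terms by steps, $Z$ is a sum of martingale increments. Since
\[
j_e^2\,\frac{1-p_e}{p_e}=\frac{j_e^2}{e^{tJ_e}-1}\leq\frac{j_e}t,
\]
each increment has conditional variance at most $\|j\|/t$. So $\E Z^2\leq t^{-1}\|j\|\,\E[|\Cl(0)|\wedge k]$. Now apply the Cauchy--Schwarz inequality and the bound $\E f\leq k^{-1}\E[|\Cl(0)|\wedge k]$.
\end{proof}

Let $w_n:=\P[n\leq|\Cl(0)|<2n]$. Under \eqref{LR}, for each integer $r\geq1$, the kernel
\[
j_r(y):=c_0r^{-d-\alpha}1_{\{0<|y|<r\}}
\]
satisfies $j_r\leq J$ and $\|j_r\|\leq2^dc_0r^{-\alpha}$.

\begin{lemma}[Lower bound]\label{L:pairs}
For all $n,r\geq1$, one has $\displaystyle w_n\leq\frac{2n}{r^d}+\sqrt{\frac{r^\alpha D_{2n}(j_r)}{c_0n}}$.
\end{lemma}

\begin{proof}
Let $A_y$ be the event that $0$ and $y$ lie in distinct clusters whose sizes are both in $[n,2n)$, and put $S:=\sum_{0<|y|<r}\P[A_y]$. By stationarity, we can translate the vertex $x$ in \eqref{Dk} to the origin, which gives
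\[
D_k(j)=\sum_yj(y)\,\E\Big[|\Cl(0)|\,1_{\{y\in V\setminus\Cl(0),\ |\Cl(0)|<k\leq|\Cl(0)|+|\Cl(y)|\}}\Big].
\]
For $k=2n$, the indicator is one on $A_y$. So $D_{2n}(j_r)\geq c_0r^{-d-\alpha}nS$.

Let $N$ be the number of vertices in $\{0,\ldots,r-1\}^d$ whose cluster size is in $[n,2n)$. At least $N(N-2n)_+$ ordered pairs of these vertices lie in distinct clusters. Hence, by Jensen's inequality,
\[
r^dS\geq\E\big[N(N-2n)_+\big]\geq\E\big[(N-2n)_+^2\big]\geq(r^dw_n-2n)_+^2.
\]
Combining the two estimates proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{P:power}}

Put $G_n:=n^{-1}\E[|\Cl(0)|\wedge n]$ and $u_n:=t^{-\kappa}n^{-\gamma}$. We must show that $G_n\leq Cu_n$. The exponents in \eqref{exps} are chosen so that
\begin{equation}\label{bal}
(n/u_n)^{\alpha/d}=nt\,u_n^2.
\end{equation}
Suppose first that $u_n\leq1$, and take $r:=\lceil(n/u_n)^{1/d}\rceil\leq2(n/u_n)^{1/d}$. Since $\E[|\Cl(0)|\wedge2n]\leq2nG_n$, Lemma~\ref{L:speed} and \eqref{bal} give
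\[
\frac{r^\alpha D_{2n}(j_r)}{c_0n}\leq C\sqrt{\frac{r^\alpha}{nt}}\,G_n\leq Cu_nG_n.
\]
Lemma~\ref{L:pairs} now yields
\begin{equation}\label{boot}
w_n\leq2u_n+C\sqrt{u_nG_n}.
\end{equation}

Assume that for some $A\geq1$ and $\eta\in[0,1]$, we have $G_n\leq Au_n^\eta$ for all $n$. Put $\eta':=(1+\eta)/2$. Then $w_n\leq C\sqrt A\,u_n^{\eta'}$ for all $n$. Indeed, this follows from \eqref{boot} if $u_n\leq1$ and is trivial otherwise. Since all clusters are finite, summing over $m\in\{1,2,4,\ldots\}$ gives
\[
G_n\leq\sum_m\Big(1\wedge\frac{2m}n\Big)w_m
\leq C\sqrt A\,u_n^{\eta'}\sum_m\Big(1\wedge\frac{2m}n\Big)\Big(\frac mn\Big)^{-\gamma\eta'}
\leq C_1\sqrt A\,u_n^{\eta'}.
\]
Here $C_1\geq1$ can be chosen independently of $n$, $t$ and $\eta$, because $\gamma/2\leq\gamma\eta'\leq\gamma<1/2$.

Our assumption holds with $A=C_1^2$ and $\eta=0$, since $G_n\leq1$. By induction, it holds with $A=C_1^2$ and $\eta=1-2^{-i}$ for every $i$. Letting $i\to\infty$ completes the proof.\qed

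\subsection{Proof of Proposition~\ref{P:gap}}

We will use the Harris and BK inequalities (see \cite{Gri99}) for the product measure $\P^V$. Put $\lambda:=(96\sqrt{2\beta t})^{-1}$. We assume that $\theta<\lambda/100$ and show that $\theta=0$.

For $R\geq1$, let $\pi_u$ be the $\P^V$-probability that $u$ is connected to a vertex at distance at least $R$ from $u$. Then $(\pi_u)_{u\in\Z}$ is stationary, and $\E\pi_0\downarrow\theta$ as $R\to\infty$. Fix $R$ such that $\E\pi_0<\lambda/100$. Call $z\in\Z$ \emph{good} if
\[
\sum_{|u-z|\leq m}\pi_u\leq\lambda m\qquad\mbox{for all }m\geq1.
\]
The maximal ergodic inequality, applied with threshold $\lambda/4$ to the averages on each side of $z$, shows that
\begin{equation}\label{good}
\P[z\mbox{ is not good}]\leq8\,\E\pi_0/\lambda<1/8.
\end{equation}

Let $X(x,K)$ be the event that an open path, all of whose edges have length at most $K$, joins $(-\infty,x-3K]$ to $[x+3K,\infty)$. It depends only on the edges inside $(x-4K,x+4K)$. Put $q(x,K):=1-\P^V[X(x,K)]$. By closing all edges of length at most $R$ between $(-\infty,x]$ and $(x,\infty)$, we see that
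\[
q(x,R)\geq q_0:=e^{-tR}\wedge\tfrac14.
\]

We use the scales $R,32R,32^2R,\ldots$ If $K$ and $L=32K$ are consecutive scales, then the \emph{children} of $(x,L)$ are the four pairs $(x_i,K)$ with $x_i:=x+8iK$ $(i=0,1,2,3)$. The descendants $(z,R)$ of $(x,L)$ at the lowest scale are its \emph{leaves}. They satisfy $|z-x|\leq L$. Let $\phi(x,L)$ be the fraction of leaves for which $z$ is good, where $(x,R)$ counts as its own leaf. We claim that at every scale,
\begin{equation}\label{qphi}
q(x,L)\geq q_0\,\phi(x,L).
\end{equation}

This is true for $L=R$. For the induction step, we may assume that $(x,L)$ has a good leaf. Then
\begin{equation}\label{pisum}
\sum_{|u-x|\leq2L}\pi_u\leq3\lambda L=96\lambda K.
\end{equation}
Let $B$ be the event that there is an open edge $\{u,v\}\subset[x-2L,x+2L]$ of length greater than $K$, such that $u$ and $v$ are each connected to distance at least $R$, by disjoint open paths that do not use this edge. By the BK inequality and \eqref{pisum},
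\[
\P^V[B]\leq\frac{\beta t}{K^2}(96\lambda K)^2=\tfrac12.
\]
Suppose that $X(x,L)$ occurs but $X(x_i,K)$ does not. Take a self-avoiding path that realises $X(x,L)$. It crosses the interval $[x_i-3K,x_i+3K]\subset[x-L,x+L]$, and in doing so it must use an edge of length in $(K,L]$. The endvertices of this edge lie in $[x-2L,x+2L]$, and the two remaining pieces of the path show that $B$ occurs.

Thus $X(x,L)$ fails if $B$ fails and at least one $X(x_i,K)$ fails. These two events are decreasing, and the four events $X(x_i,K)$ are independent under $\P^V$. By Harris' inequality and the induction hypothesis,
\[
q(x,L)\geq\tfrac12\Big(1-\prod_i\big(1-q(x_i,K)\big)\Big)
\geq\tfrac14\Big(1\wedge\sum_iq(x_i,K)\Big)
\geq\tfrac14\big(1\wedge4q_0\phi(x,L)\big)=q_0\phi(x,L).
\]
This proves \eqref{qphi}.

By \eqref{good} and Markov's inequality, $\P[\phi(x,L)<1/2]\leq1/4$. So with probability at least $1/2$, both $q(-4L,L)$ and $q(4L,L)$ are at least $q_0/2$. The $\P^V$-probability that no open edge longer than $L$ has an endvertex in $[-7L,7L]$ is at least $e^{-30\beta t}$. If this happens and both events $X(\pm4L,L)$ fail, then no infinite cluster meets $[-L,L]$. By Harris' inequality,
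\[
\P\big[\mbox{no infinite cluster meets }[-L,L]\big]\geq\tfrac18q_0^2e^{-30\beta t}
\]
at all scales $L$. If $\theta>0$, then by ergodicity the left-hand side tends to zero as $L\to\infty$. Hence $\theta=0$.\qed

\section{Frozen percolation on $\Z^d$}

\subsection{Existence}\label{S:exist}

\begin{proof}[Proof of Theorem~\ref{T:exist}]
Choose a countable dense subset $\Delta\subset\Xi$ that contains the countably many points of $\Xi$ that are isolated from the right. Let $\Xi_m$ be finite sets that increase to $\Delta$, and let $Y^m$ be the burning times of the solution \eqref{rec} for $\Xi_m$. We write $\Cl^m_t(x)$ for its clusters. By Theorem~\ref{T:law}, formula \eqref{clus} and Proposition~\ref{P:power},
\begin{equation}\label{apriori}
\P\big[Y^m_0>t,\ |\Cl^m_t(0)|\geq n\big]\leq Ct^{-\kappa}n^{-\gamma}\qquad(t\in\Xi_m).
\end{equation}

For $x\in\Z^d$ and integer $i\geq1$, let $\ell_{x,i}$ be the maximal length of an edge of $E^i$ at $x$, or zero if there is none. The collection $\ell$ of these finite integers is a function of $\tau$. By compactness of $[0,\infty]$ and Skorokhod's theorem, after passing to a subsequence, we can find copies $(\tau^m,\ell^m,Y^m)$ that converge a.s., coordinatewise, to a stationary limit $(\tau,\ell,Y)$. The law of $(\tau^m,\ell^m)$ does not depend on $m$, so $(\tau,\ell)$ has the same law. Since $Y^m_x\geq1$ and $\Xi$ is closed, $Y_x\in\Xi\cup\{\infty\}$.

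Define $\F$ by \eqref{FY} and let $\Cl_t(x)$ be the corresponding clusters. By Lemma~\ref{L:FY}, it suffices to prove that \eqref{Y} holds. We first observe that
\begin{equation}\label{const}
Y_x=Y_y\qquad\mbox{for all }e=\{x,y\}\notin\F.
\end{equation}
Indeed, the strict inequality $\tau_e<Y_x\wedge Y_y$ also holds in the $m$-th model for large $m$, and then $Y^m_x=Y^m_y$.

\emph{Burning clusters are infinite.} Let $s:=Y_x<\infty$ and $k\geq1$. For large $m$, we have $Y^m_x<s+1$, and there is a self-avoiding path of $k$ steps from $x$ whose vertices $z$ satisfy $Y^m_z=Y^m_x$ and whose edges satisfy $\tau^m_e<Y^m_x$. Each coordinate of $\ell^m$ is eventually constant, so for large $m$ these paths belong to a fixed finite collection. One of them occurs infinitely often. In the limit, we obtain a path of $k$ steps from $x$ along which $Y_z=s$ and $\tau_e\leq s$. In particular, infinitely many vertices have burning time $s$.

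To see that the edges of this path are not frozen, we show that a.s.\ no burning time equals an activation time. Let $x$ send unit mass to $z$ if $Y_x=\tau_e$ for some edge $e$ at $z$. Since the activation times are distinct, each vertex sends mass at most two. By stationarity, the expected mass received by a vertex is then also at most two. But if $Y_x=\tau_e$, then by what we have just proved, the endvertices of $e$ receive infinite mass. So this a.s.\ does not happen. Hence $\tau_e<s$ along our path, and since $k$ is arbitrary, $\Cl_s(x)$ is infinite.

\emph{Unburnt clusters are finite.} Fix $t\in\Delta$ and $n\geq1$. Almost surely, no activation time equals $t$. So by \eqref{const}, on the event $\{Y_0>t,\ |\Cl_t(0)|\geq n\}$, there is a set of $n$ vertices $z$ with $Y_z>t$ that contains $0$ and is connected by edges with $\tau_e<t$. These finitely many strict inequalities also hold in the $m$-th model for large $m$. By Fatou's lemma, \eqref{apriori} therefore holds for the limit. Letting $n\to\infty$, we see that a.s.\ $\Cl_t(x)$ is finite for all $x$ and all $t\in\Delta$ with $t<Y_x$. If $s\in\Xi$ and $s<Y_x$, then by our choice of $\Delta$, there is a $t\in\Delta\cap[s,Y_x)$. So $\Cl_s(x)\subset\Cl_t(x)$ is finite.

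This proves \eqref{Y}, so $\F$ is a stationary solution. Almost every ergodic component of its law is an ergodic solution.
\end{proof}

\subsection{Criticality}\label{S:soc}

\begin{proof}[Proof of Theorem~\ref{T:soc}]
Since $\Xi=(0,\infty)$, the cluster $\Cl_t(0)$ is finite if and only if $Y_0>t$. By Theorem~\ref{T:law} and \eqref{clus}, Proposition~\ref{P:power} applies to $V_t$ for every $t>0$. This gives (i). Taking $n=1$ shows that $\P[Y_0>t]\leq Ct^{-\kappa}$, so $Y_0<\infty$ a.s.

For (ii) and (iii), we follow the flow of mass past size $n$. Put
\[
\rho_n(t):=\P\big[n\leq|\Cl_t(0)|<\infty\big],\qquad
H_n(t):=\P\big[|\Cl_t(0)|\geq n\big]=\P[Y_0\leq t]+\rho_n(t).
\]
Suppose that $|\Cl_t(0)|<n\leq|\Cl_{t+\delta}(0)|$. Burning times are constant on clusters, so $\Cl_{t+\delta}(0)\subset V_t$. Hence some edge that is activated in $(t,t+\delta]$ joins $\Cl_t(0)$ to another cluster $\Cl'$ of $E^t[V_t]$. Either $|\Cl_t(0)|+|\Cl'|\geq n$, or a second edge that is activated in $(t,t+\delta]$ leaves the set $\Cl_t(0)\cup\Cl'$, which then has fewer than $n$ elements.

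By Theorem~\ref{T:law}, given the graph $E^t[V_t]$, the remaining edges $e\subset V_t$ are activated in $(t,t+\delta]$ independently, with probabilities at most $\delta J_e$. With $D_n$ as in \eqref{Dk} for $V=V_t$, Lemma~\ref{L:speed} gives
\[
0\leq H_n(t+\delta)-H_n(t)\leq\delta D_n(J)+n^2\delta^2\leq\delta\,\frac{g_n(t)}{\sqrt{tn}}+n^2\delta^2.
\]
So $H_n$ is locally Lipschitz on $(0,\infty)$, with $H_n'(t)\leq g_n(t)/\sqrt{tn}$ for a.e.\ $t$. Integrating, we find that
\begin{equation}\label{flux}
\P[a<Y_0\leq b]\leq\rho_n(a)+\frac1{\sqrt n}\int_a^b\frac{g_n(t)}{\sqrt t}\,\di t.
\end{equation}
Letting $n\to\infty$ proves (ii).

For (iii), since $Y_0\geq1$, we may assume that $a\geq1/2$ and $b-a\leq1$. By (i), the right-hand side of \eqref{flux} is at most $Cn^{-\gamma}+C(b-a)n^{1/2-\gamma}$. The choice $n=\lceil(b-a)^{-2}\rceil$ gives the stated bound. By the ergodic theorem, a.s.\ for all rational $a<b$, the set $\{x:a<Y_x\leq b\}$ has density $\P[a<Y_0\leq b]$. Each cluster of $E\setminus\F$ has a single, finite burning time, so it is contained in such sets of arbitrarily small density. These clusters are infinite and cover $\Z^d$, so there are infinitely many of them.

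It remains to prove (iv). The law of $Y_0$ has no atoms, so $\Sigma$ is perfect. With probability $e^{-t}$, no edge at $0$ is activated by time $t$, so $\Sigma$ is unbounded. We know that $Y_0\geq t_c$. If $\P[Y_0\leq t]=0$ for some $t>t_c$, then $V_t=\Z^d$ a.s.\ and $E^t[V_t]$ has an infinite cluster, which contradicts \eqref{clus}. So $\min\Sigma=t_c$.

Finally, let $t$ be a limit of points of $\Sigma\cap(t,\infty)$. By Theorem~\ref{T:law}, $E^s[V_t]$ is percolation on $V_t$ with parameter $s$. For $s=t$, it has no infinite cluster. For $s>t$, we have $\P[t<Y_0\leq s]>0$, so by ergodicity there is a.s.\ a vertex $x$ with $t<Y_x\leq s$. Then $\Cl_s(x)$ is an infinite connected subset of $E^s[V_t]$. Thus the critical parameter of $V_t$ is $t$.
\end{proof}

\subsection{Almost sure uniqueness}\label{S:unique}

\begin{proof}[Proof of Theorem~\ref{T:unique}]
We choose the times $t_k$ inductively. Put $t_0:=0$. Given $t_1<\cdots<t_k$, define $V^k$ by \eqref{rec} and put
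\[
\theta_k(t):=\P\big[0\in V^k\mbox{ and }0\mbox{ percolates in }E^t[V^k]\big],\qquad
t_{k+1}:=\inf\{t:\theta_k(t)>0\}.
\]
We stop if $t_{k+1}=\infty$. The function $\theta_k$ is nondecreasing and satisfies $\theta_k(t_k)=0$. It is right-continuous, by the argument at the start of the proof of Lemma~\ref{L:FY}.

By Theorem~\ref{T:law}, applied with $\Xi=\{t_1,\ldots,t_k\}$, the graph $E^t[V^k]$ is percolation on $V^k$ with parameter $t$. It is ergodic, being a translation covariant function of $\tau$. By Proposition~\ref{P:gap}, for each $t$, either $\theta_k(t)=0$ or $\theta_k(t)\geq c(\beta t)^{-1/2}$. Together with right-continuity, this shows that $t_{k+1}>t_k$ and, if $t_{k+1}<\infty$, that
\[
\P\big[0\in V^k\setminus V^{k+1}\big]=\theta_k(t_{k+1})\geq c(\beta t_{k+1})^{-1/2}.
\]
The probabilities on the left sum to at most one, so the set $\{t_1,t_2,\ldots\}$ is locally finite.

Let $\F$ be the solution \eqref{rec} for this set of times. Almost surely, $E^t[V^k]$ has no infinite cluster for any $k$ and $t<t_{k+1}$. So $\Cl_t(x)$ is finite for all $t<Y_x$, and \eqref{Y} also holds with $\Xi=(0,\infty)$. By Lemma~\ref{L:FY}, $\F$ solves \eqref{froz} for $\Xi=(0,\infty)$.

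Now let $\F'$ be any solution for $\Xi=(0,\infty)$, stationary or not, with burning times $Y'$. Assume that $\{x:Y'_x>t_k\}=V^k$, which is true for $k=0$. Since $Y'$ is constant on open clusters, the cluster of $x\in V^k$ at any time $t$ is contained in its cluster in $E^t[V^k]$. Hence $Y'_x\geq t_{k+1}$ on $V^k$. If $t_{k+1}<\infty$, then a.s.\ no activation time equals $t_{k+1}$, so by \eqref{FY} all edges of $E^{t_{k+1}}[V^k]$ are open. Therefore $Y'_x=t_{k+1}$ if and only if $x\in V^k\setminus V^{k+1}$. By induction $Y'=Y$, and hence $\F'=\F$ a.s.
\end{proof}

\end{document}
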